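\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Avg}{\operatorname*{Avg}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cube}{\{\pm1\}^n}

\title{Counting in Spin Glasses up to the Critical Temperature\\ via Chebyshev Extrapolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give a fully polynomial randomized approximation scheme for the partition function of every mixed $p$-spin Ising model without external field, throughout the replica-symmetric phase. It works for all but a polynomially small fraction of instances, and it also estimates Gibbs averages. For general mixtures, earlier algorithms either required a very high temperature, or took quasi-polynomial time and stopped at the second-moment threshold. Our range includes the shattered phase, where the Gibbs measure breaks into exponentially many clusters. The algorithm runs a Markov chain only at very high temperatures and extrapolates the noisy results to the target temperature from Chebyshev nodes. The analysis rests on a new bound for the partition function at complex temperatures, valid all the way to the phase transition.
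\end{abstract}

\section{Introduction}

Mean-field spin glasses are a standard test case for average-case counting. The input is a random polynomial $H$ on $\cube$, and the task is to approximate the partition function, the average of $e^{\beta H(x)}$ over the cube. Quadratic $H$ gives the Sherrington--Kirkpatrick (SK) model, and homogeneous $H$ of degree $p$ gives the pure $p$-spin model. Each model has a critical inverse temperature $\beta_c$ at which replica symmetry breaks. We study whether the partition function can be approximated in polynomial time for every $\beta<\beta_c$.

\paragraph{Motivation.}
Most approximate counting algorithms work by sampling \cite{JVV}, and sampling meets an obstacle well before $\beta_c$. Consider the pure $p$-spin model as $p$ grows. Then $\beta_c$ tends to $\sqrt{2\log 2}$ \cite{Tal00}. For each $\beta\in(\sqrt{\log 2},\sqrt{2\log 2})$ and large $p$, the Gibbs measure is \emph{shattered}: it is carried by exponentially many well-separated clusters, each of exponentially small mass \cite{GJK}. This is the usual obstruction to local Markov chains, and it is natural to ask whether it obstructs counting too. The question also arises in statistics, since the normalized partition function is the likelihood ratio for detecting a planted rank-one tensor \cite{Chen}.

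\paragraph{Our Techniques.}
We take our strategy from the entropy sketch of Harvey, Nelson and Onak \cite{HNO}. Their target sits at a parameter value where no efficient estimator is available. They estimate it at other values, placed at Chebyshev nodes, and extrapolate. Smoothness controls the interpolation error, and the growth of Chebyshev polynomials controls the amplification of noise.

Our parameter is the temperature, and our noisy estimates come from Glauber dynamics on a short interval around $\beta=0$. The target is now far from the nodes, so $K$ nodes amplify noise by $e^{O(K)}$. We can afford this, because $K=O(\log(n/\eps))$ nodes will suffice and the Markov chain can reach any inverse-polynomial accuracy.

The main difficulty is to prove the required smoothness. We show that the normalized partition function has bounded expected modulus on a complex neighborhood of $[0,\beta]$ whose width does not depend on $n$. Term-by-term bounds lose an exponential factor here, and the second moment is exponentially large in part of our range. We discard the configurations that are surrounded by too much Gibbs weight, and show that this removes the large terms of the second moment while preserving its cancellations.

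Several ingredients have precedents. Analytic continuation from infinite temperature, after composing with a map from the disc, is Barvinok's method \cite{Bar}. That method uses exact Taylor coefficients, whose computation takes quasi-polynomial time in general and polynomial time on bounded-degree graphs \cite{PR}. Extrapolation of analytic functions from noisy data is studied in numerical analysis \cite{DT}. We also use the planting argument of \cite{ACO}, the Franz--Parisi potential \cite{FP}, and Talagrand's truncation and convexity arguments \cite{Tal00,Tal03}. Our complex bound is consistent with Derrida's phase diagram for the random energy model \cite{Der}.

\paragraph{Partition Function Estimation.}
Limit theorems describe the fluctuations of the partition function at high temperature \cite{ALR,BKL,Chen}. The approximations they provide have an error that is fixed by $n$. At the other extreme, exact computation for the SK model is hard on average \cite{GK}. The algorithmic goal in between is a fully polynomial randomized approximation scheme (FPRAS): relative error $\eps$ in time polynomial in $n$ and $1/\eps$.

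Rapid mixing gives an FPRAS at sufficiently high temperature, both for the SK model \cite{EKZ,AKV} and for general mixtures \cite{ABXY,AJKPV}. The range of $\beta$ covered by the latter results shrinks to zero as $p$ grows. The closest work to ours is by Bencs, Huang, Lee, Liu and Regts \cite{BHLLR}. They locate the complex zeros of the partition function and obtain a deterministic quasi-polynomial algorithm throughout the \emph{second-moment regime}. For the SK model that regime is the whole replica-symmetric phase. In general it is smaller: it never extends beyond $\sqrt{\log 2}$, by \eqref{eq:pair} below.

Two questions remain: whether polynomial time is possible, and whether the rest of the phase can be reached. Theorem~\ref{thm:main} answers both by giving an FPRAS for every mixture and every $\beta<\beta_c$. Wherever a fast sampler is available, for instance for the SK model, it offers another route to an FPRAS. Between the second-moment threshold and $\beta_c$ we know of no earlier approximation scheme, even a quasi-polynomial one.

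Our algorithm is randomized, unlike that of \cite{BHLLR}. The exponent in its running time depends on the model and on $\beta$, and grows without bound as $\beta\to\beta_c$.

\paragraph{Gibbs Averages.}
The same algorithm estimates the Gibbs average of any bounded function chosen independently of the instance. For fixed $k$ it therefore computes all $k$-spin correlations to any inverse-polynomial accuracy, including in the shattered phase. It does not produce samples from the Gibbs measure.

\paragraph{Other Partition Functions.}
The extrapolation step is not specific to random instances. Section~\ref{sec:worst} uses it to approximate the ferromagnetic Ising partition function in a complex field, on arbitrary graphs.

\section{Preliminaries}\label{sec:prelim}

Fix an integer $D\ge2$ and reals $\gamma_2,\dots,\gamma_D\ge0$ with $\sum_p\gamma_p^2=1$. The \emph{mixture} is $\xi(t)=\sum_p\gamma_p^2t^p$, so $|\xi(t)|\le t^2$ on $[-1,1]$. The input is an array $g$ of independent standard Gaussians, which defines
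\[
H(x)=\sum_{p=2}^D\frac{\gamma_p}{n^{(p-1)/2}}\sum_{i_1,\dots,i_p\in[n]}g_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},\qquad x\in\cube .
\]
Write $H(x)=g\cdot v_x$. Then $v_x\cdot v_y=n\,\xi(R_{xy})$, where $R_{xy}=x\cdot y/n$ is the \emph{overlap}. We use $\Avg$ for uniform averages over $\cube$, and $\Pr$ and $\E$ for the standard Gaussian law. The partition function is $Z(\beta)=\Avg_xe^{\beta H(x)}$.

For $z\in\mathbb C$ and $\varphi:\cube\to[-1,1]$, define
\[
w_x(z)=e^{zH(x)-nz^2/2},\qquad X(z)=\Avg_xw_x(z),\qquad X_\varphi(z)=\Avg_x\varphi(x)w_x(z).
\]
These are entire functions of $z$. We have $Z(\beta)=e^{n\beta^2/2}X(\beta)$, and the Gibbs average of $\varphi$ is $\langle\varphi\rangle_\beta=X_\varphi(\beta)/X(\beta)$. For $z=\sigma+i\tau$,
\begin{equation}\label{eq:pair}
\E\,w_x(z)=1,\qquad \E\big[w_x(z)\overline{w_y(z)}\big]=e^{n|z|^2\xi(R_{xy})},\qquad |w_x(z)|=e^{n\tau^2/2}\,w_x(\sigma).
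\end{equation}
In particular the terms $x=y$ give $\E X(\beta)^2\ge2^{-n}e^{n\beta^2}$.

Call $\beta\ge0$ \emph{annealed} if $\E\log X(\beta)=o(n)$. The critical value $\beta_c$ is the supremum of the annealed values. We use nothing about $\beta_c$ beyond this definition.

For real $\sigma$, the \emph{planted law} $Q_{\sigma,x}$ is the law of $g+\sigma v_x$. Its density with respect to $\Pr$ is $w_x(\sigma)$, and we write $\E_{\sigma,x}$ for its expectation. The mixture $Q_\sigma=\Avg_xQ_{\sigma,x}$ has density $X(\sigma)$. Multiplying each $g_{i_1\dots i_p}$ by $x_{i_1}\cdots x_{i_p}$ preserves $\Pr$ and acts on the cube by coordinatewise multiplication by $x$. Hence the law of $X(\sigma)$ under $Q_{\sigma,x}$ does not depend on $x$. The same holds for partial sums of $X(\sigma)$ defined by the overlap with $x$. The logarithm of any such nonempty sum is a convex, $|\sigma|\sqrt n$-Lipschitz function of $g$.

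Constants may depend on $\xi$ and on the fixed parameters, but never on $n$, $\eps$ or $\varphi$. Logarithms are natural. We count arithmetic operations, elementary functions and evaluations of $\varphi$ at unit cost. We rely on three published results.

\begin{fact}[Gaussian concentration \cite{BLM}]\label{fact:conc}
If $f$ is $L$-Lipschitz, then $\E e^{t(f-\E f)}\le e^{t^2L^2/2}$ for all real $t$. Thus $f-\E f\ge s$ and $f-\E f\le-s$ each have probability at most $e^{-s^2/(2L^2)}$ for $s\ge 0$.
\end{fact}

\begin{fact}[Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}]\label{fact:glauber}
There is an absolute constant $a_0>0$ with the following property. If $f$ is multilinear and $\|\nabla^2f\|_{\rm op}\le a_0$ on $[-1,1]^n$, then Glauber dynamics for the measure proportional to $e^f$ on $\cube$ has spectral gap $\Omega(1/n)$.
\end{fact}

\begin{fact}[Spiked Wigner matrices \cite{CDF}]\label{fact:bbp}
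Let $W$ be an $n\times n$ GOE matrix with off-diagonal variance $1/n$, and let $u$ be a unit vector. Then $\lambda_{\max}(W)\to2$ in probability. For fixed $\lambda>1$, we have $\lambda_{\max}(W+\lambda uu^{\top})\to\lambda+1/\lambda$ in probability.
\end{fact}

\section{Estimating the Partition Function}\label{sec:alg}

\subsection{Overview}

Our main result is as follows.

\begin{theorem}\label{thm:main}
Fix a mixture $\xi$, an inverse temperature $\beta\in(0,\beta_c)$ and a constant $A>0$. There is a randomized algorithm with the following guarantee. For every $n$ and every $\varphi:\cube\to[-1,1]$ there is a set $\mathcal G$ of inputs with $\Pr[\mathcal G]\ge1-O(n^{-A})$. For all $g\in\mathcal G$ and all $\eps\in(0,1)$, the algorithm runs in time $(n/\eps)^{O(1)}$, and with probability at least $3/4$ returns $\tilde Z$ and $\tilde\varphi$ satisfying
\[
|\tilde Z-Z(\beta)|\le\eps Z(\beta)\qquad\text{and}\qquad|\tilde\varphi-\langle\varphi\rangle_\beta|\le\eps .
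\]
\end{theorem}

The set $\mathcal G$ does not depend on $\eps$, so a single typical instance can be solved to any accuracy. Taking $A>k$ and a union bound over monomials $\varphi$ gives the claim about $k$-spin correlations.

The algorithm uses a fixed change of variable $\psi$, a constant $a>0$, and a number of nodes $K+1=O(\log(n/\eps))$. All three are specified in Section~\ref{sec:correct}.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm 1.} Extrapolating from high temperature.
\begin{enumerate}\itemsep0pt
\item Set $y_i=a\cos(i\pi/K)$ for $0\le i\le K$, and set $y^*=\psi^{-1}(\beta)$.
\item For each $i$, estimate $X(\psi(y_i))$ and $X_\varphi(\psi(y_i))$ by Glauber dynamics.
\item Let $\tilde p$ and $\tilde p_\varphi$ be the polynomials of degree at most $K$ through these estimates.
\item Return $\tilde Z=e^{n\beta^2/2}\,\tilde p(y^*)$ and $\tilde\varphi=\tilde p_\varphi(y^*)/\tilde p(y^*)$.
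\end{enumerate}}}

\subsection{Estimates at High Temperature}

Step 2 is supplied by Fact~\ref{fact:glauber} and the usual reduction from counting to sampling. The details are in Appendix~\ref{app:alg}.

\begin{lemma}\label{lem:high}
There is a constant $b>0$ such that, for all $g$ outside a set of probability $4e^{-n}$, the following holds. Given $t\in[-b,b]$ and $\delta\in(0,1)$, one can estimate both $X(t)$ and $X_\varphi(t)$ to additive error $\delta X(t)$, with failure probability at most $\delta$, in time $(n/\delta)^{O(1)}$.
\end{lemma}

It matters that $b$ is a constant. Uniform sampling would handle $|t|\le n^{-1/2}$, but nodes in so short an interval amplify noise by $n^{\Theta(K)}$, and the running time would be quasi-polynomial.

\subsection{Extrapolation}

\subsubsection{Chebyshev Nodes}

Let $T_K$ be the Chebyshev polynomial of degree $K\ge1$, and let $\eta_j=\cos(j\pi/K)$ for $0\le j\le K$. Recall that $T_K(\eta_j)=(-1)^j$ and that $T_K(s)\le(2s)^K$ for $s\ge1$ \cite{Riv}. The next lemma is the two-part error analysis of \cite{HNO}, adapted to analytic functions and to a distant, possibly complex, target.

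\begin{lemma}\label{lem:extrap}
Let $|y^*|<r$ and $0<a\le(r-|y^*|)/3$. Put
\[
q=\frac{|y^*|+a}{r-a}<1,\qquad\Lambda=\frac{2|y^*|}{a}+4 .
\]
Let $f$ be analytic near the disc $|y|\le r$, with $|f|\le M$ on that disc. If $\tilde p$ has degree at most $K$ and $|\tilde p(a\eta_j)-f(a\eta_j)|\le\delta$ for all $j$, then
\[
|\tilde p(y^*)-f(y^*)|\le\frac{r}{r-|y^*|}\,Mq^{K+1}+\Lambda^K\delta .
\]
\end{lemma}

\begin{proof}
Let $p$ interpolate $f$ exactly at the nodes, and let $\omega(y)=\prod_j(y-a\eta_j)$. Hermite's remainder formula states that
\[
f(y^*)-p(y^*)=\frac1{2\pi i}\oint_{|y|=r}\frac{\omega(y^*)}{\omega(y)}\,\frac{f(y)}{y-y^*}\,dy .
\]
On the contour $|\omega(y^*)/\omega(y)|\le q^{K+1}$, which gives the first term.

For the second, let $\ell_0,\dots,\ell_K$ be the Lagrange basis for $\eta_0,\dots,\eta_K$. Put $t=y^*/a$ and $s=|t|+2$. Since $|t-\eta_j|\le s-\eta_j$ for every $j$, we have $|\ell_j(t)|\le|\ell_j(s)|$. The sign of $\ell_j(s)$ is $(-1)^j=T_K(\eta_j)$. Therefore
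\[
|\tilde p(y^*)-p(y^*)|\le\delta\sum_j|\ell_j(s)|=\delta\,T_K(s)\le\delta\Lambda^K.\qedhere
\]
\end{proof}

\subsubsection{Correctness}\label{sec:correct}

By the definition of $\beta_c$, we can fix $\beta<\beta_1<\beta_2$ with $\beta_2$ annealed. We need an upper bound on $X$ in the complex plane and a lower bound at the target. Both are established in Section~\ref{sec:complex}.

\begin{theorem}\label{thm:complex}
There are constants $h,C>0$ such that, for all large $n$ and all $\varphi:\cube\to[-1,1]$,
\[
\E|X_\varphi(z)|\le C\qquad\text{whenever }\ |\mathrm{Re}\,z|\le\beta_1\ \text{ and }\ |\mathrm{Im}\,z|\le h .
\]
\end{theorem}

\begin{lemma}\label{lem:lower}
For every $A>0$ and all large $n$, we have $\Pr[X(\beta)<n^{-A}]\le n^{-A}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On the unit disc define
\[
\psi(y)=\frac{2h}{\pi}\log\frac{1+y}{1-y}.
\]
This map is an odd increasing bijection from $(-1,1)$ to $\mathbb R$. It satisfies $|\mathrm{Im}\,\psi(y)|<h$ and $|\mathrm{Re}\,\psi(y)|\le\psi(|y|)$. Put
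\[
y^*=\psi^{-1}(\beta),\qquad r_1=\psi^{-1}(\beta_1),\qquad r=(y^*+r_1)/2 .
\]
Choose $a>0$ with $a\le(r-y^*)/3$ and $\psi(a)\le b$. All of these are constants.

The map $\psi$ sends the circle $|y|=r_1$ into the rectangle of Theorem~\ref{thm:complex}. By Cauchy's formula on that circle,
\[
\E\sup_{|y|\le r}|X_\varphi(\psi(y))|\le\frac{Cr_1}{r_1-r},
\]
and the same holds for $X$. Let $M=n^A$. Let $\mathcal G$ consist of the inputs for which Lemma~\ref{lem:high} applies, both $X\circ\psi$ and $X_\varphi\circ\psi$ are bounded by $M$ on $|y|\le r$, and $X(\beta)\ge1/M$. Markov's inequality and Lemmas~\ref{lem:high} and~\ref{lem:lower} give $\Pr[\mathcal G]\ge1-O(n^{-A})$.

Take $q$ and $\Lambda$ from Lemma~\ref{lem:extrap}. Let $K\ge1$ be the least integer with
\[
\frac{r}{r-y^*}Mq^{K+1}\le\frac{\eps}{8M},\qquad\text{and set}\qquad\delta=\frac{\eps}{8M\Lambda^K}.
\]
Then $K=O(\log(n/\eps))$ and $1/\delta=(n/\eps)^{O(1)}$. Apply Lemma~\ref{lem:high} at each $\psi(y_i)\in[-b,b]$ with parameter $\delta/M$. This takes time $(n/\eps)^{O(1)}$. For $g\in\mathcal G$, all the estimates have error at most $\delta$, except with probability $(K+1)\delta/M\le1/4$.

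In that case Lemma~\ref{lem:extrap} shows that $\tilde p(y^*)$ and $\tilde p_\varphi(y^*)$ are within $\eps/(4M)\le\eps X(\beta)/4$ of $X(\beta)$ and $X_\varphi(\beta)$, respectively. So $\tilde Z$ has relative error at most $\eps/4$. Since $|X_\varphi(\beta)|\le X(\beta)$, the error of $\tilde\varphi$ is at most $(\eps/2)/(1-\eps/4)\le\eps$.
\end{proof}

\section{Bounding the Partition Function at Complex Temperatures}\label{sec:complex}

This section proves Theorem~\ref{thm:complex}. The second moment is a sum over pairs of configurations, and we treat pairs differently according to their overlap. The assumption that $\beta_2$ is annealed enters only through the following lemma. It says that no test detects the planted law with an exponentially small false-alarm probability. The proof is a version of the planting argument of \cite{ACO} and appears in Appendix~\ref{app:complex}.

\begin{lemma}\label{lem:test}
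Fix $c>0$. For all large $n$, every event $E$ with $\Pr[E]\le e^{-cn}$ has $Q_{\beta_2}(E)<1/2$. The event may also depend on auxiliary randomness that is independent of $g$ and has the same law under both measures.
\end{lemma}

\subsection{Pairs with Small Overlap}

Let $\bar\beta=(\beta_1+\beta_2)/2$. Pairs with small overlap can be handled by computing their expected contribution directly, as the next lemma shows. It is also proved in Appendix~\ref{app:complex}.

\begin{lemma}\label{lem:small}
There are constants $u_0\in(0,1)$ and $\theta,C_0>0$ such that, for all $n$, all $x$ and all $s\in[0,\bar\beta]$,
\[
\Avg_y\ \one\big[\xi(R_{xy})<u_0\big]\,\exp\big(ns^2\xi(R_{xy})+\theta nR_{xy}^2\big)\le C_0 .
\]
\end{lemma}

\subsection{Pairs with Large Overlap}

Say that $y$ is \emph{aligned} with $x$ if $\xi(R_{xy})\ge u_0$. Every $x$ is aligned with itself. For $\sigma\in[0,\beta_1]$, define
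\[
F_x=\Avg_y\ \one\big[\xi(R_{xy})\ge u_0\big]\,w_y(\sigma).
\]
The planted mean $\E_{\sigma,x}F_x$ may be exponentially large, which is why the second moment fails. We show that the typical planted value of $F_x$ is exponentially small. Otherwise a little additional signal would make the planted configuration easy to detect.

\begin{lemma}\label{lem:aligned}
There are constants $c_0,C_1>0$ and $\eta\in(0,1]$ such that, for all large $n$, all $\sigma\in[0,\beta_1]$ and all $x$,
\[
Q_{\sigma,x}\big(F_x>e^{-c_0n}\big)\le e^{-c_0n}\qquad\text{and}\qquad\big(\E X(\sigma)^{1+\eta}\big)^{1/(1+\eta)}\le C_1 .
\]
\end{lemma}

\begin{proof}
Let $\kappa=(\beta_2^2-\beta_1^2)u_0^2/4$. We first claim that, for all large $n$ and all $\sigma\in[0,\beta_1]$,
\begin{equation}\label{eq:quantile}
Q_{\sigma,x}\big(F_x\ge e^{-\kappa n}\big)<3/4 .
\end{equation}
Suppose that this fails for some $\sigma$. By symmetry it then fails for every $x$. Put $\rho=\sqrt{\beta_2^2-\sigma^2}$ and $t=\rho u_0$. Draw an auxiliary standard Gaussian array $g'$, and set
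\[
g_1=(\sigma g+\rho g')/\beta_2,\qquad g_2=(\rho g-\sigma g')/\beta_2 .
\]
Under $\Pr$, these are independent standard Gaussian arrays. Under $Q_{\beta_2,x}$, they are independent with identity covariance and means $\sigma v_x$ and $\rho v_x$.

Write $w_y(\cdot\,;g_k)$ for the weights computed from $g_k$, and consider
\[
S=\Avg_y\,w_y(\sigma;g_1)\,w_y(t;g_2).
\]
Since $\E S=1$, we have $\Pr[S\ge e^{\kappa n/2}]\le e^{-\kappa n/2}$.

Now work under $Q_{\beta_2,x}$, and write $g_2=\hat g+\rho v_x$. If $y$ is aligned with $x$, then
\[
\log w_y(t;g_2)\ \ge\ t\,\hat g\cdot v_y+nt\rho u_0-nt^2/2\ \ge\ t\,\hat g\cdot v_y+2\kappa n .
\]
Let $\bar v$ be the mean of $v_y$ over the aligned $y$, with weights proportional to $w_y(\sigma;g_1)$. Keep only the aligned terms of $S$ and apply Jensen's inequality. This gives
\[
S\ge F_x(g_1)\,\exp\big(t\,\hat g\cdot\bar v+2\kappa n\big).
\]
The vector $\bar v$ is independent of $\hat g$ and has norm at most $\sqrt n$. So $\hat g\cdot\bar v\ge-\sqrt n$ with probability at least $3/4$. By assumption, $F_x(g_1)\ge e^{-\kappa n}$ with probability at least $3/4$. Hence, with probability at least $1/2$,
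\[
S\ge e^{\kappa n-\beta_2\sqrt n}\ge e^{\kappa n/2}.
\]
This holds for every $x$, and so contradicts Lemma~\ref{lem:test} with $c=\kappa/2$. We have proved \eqref{eq:quantile}.

The function $\log F_x$ is $\beta_1\sqrt n$-Lipschitz. By \eqref{eq:quantile} and Fact~\ref{fact:conc}, we get $\E_{\sigma,x}\log F_x\le-3\kappa n/4$ for large $n$. A second use of Fact~\ref{fact:conc} gives the first assertion, with $c_0=\min\{\kappa/2,\ \kappa^2/(32\beta_1^2)\}$. For $\eta=\min\{1,\kappa/\beta_1^2\}$ it also gives
\[
\E_{\sigma,x}F_x^\eta\le\exp\big(-3\eta\kappa n/4+\eta^2\beta_1^2n/2\big)\le1 .
\]
Finally, $\E_{\sigma,x}[X(\sigma)-F_x]\le C_0$ by \eqref{eq:pair} and Lemma~\ref{lem:small}. The map $u\mapsto u^\eta$ is subadditive and concave, so
\[
\E X(\sigma)^{1+\eta}=\E_{\sigma,x}X(\sigma)^\eta\le\E_{\sigma,x}\big(X(\sigma)-F_x\big)^\eta+\E_{\sigma,x}F_x^\eta\le C_0^\eta+1 .\qedhere
\]
\end{proof}

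\subsection{The Truncated Second Moment}

Let $G_x$ be the event $F_x\le e^{-c_0n}$. We keep the configuration $x$ only when $G_x$ occurs. These indicators depend on $g$, so they disturb the cancellation in \eqref{eq:pair}. To bound the disturbance we use a second, much smaller overlap threshold $u_1$.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Choose $u_1$ and then $h$ so that
\[
0<u_1\le\min\Big\{u_0,\ \frac{c_0\eta}{4\beta_1^2}\Big\},\qquad 0<h\le\bar\beta-\beta_1,\qquad h^2\le\min\Big\{\theta u_1,\ \frac{c_0\eta}{4}\Big\}.
\]
Let $z=\sigma+i\tau$ lie in the rectangle, so that $|z|\le\bar\beta$. Replacing $g$ by $-g$ if necessary, assume $\sigma\ge0$. Define
\[
Y=\Avg_x\,\varphi(x)\,w_x(z)\,\one_{G_x}.
\]
By \eqref{eq:pair} and Lemma~\ref{lem:aligned},
\[
\E|X_\varphi(z)-Y|\le e^{nh^2/2}\Avg_xQ_{\sigma,x}(G_x^c)\le e^{nh^2/2-c_0n}\le1 .
\]
It therefore suffices to bound
\[
\E|Y|^2=\Avg_{x,y}\ \varphi(x)\varphi(y)\,\E\big[w_x(z)\overline{w_y(z)}\,\one_{G_x}\one_{G_y}\big].
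\]
We split the pairs into three classes and bound the modulus of each contribution.

\paragraph{Case 1: $\xi(R_{xy})\ge u_0$.}
Take absolute values and drop $\one_{G_y}$. The contribution is at most
\[
e^{nh^2}\Avg_x\E\big[w_x(\sigma)\one_{G_x}F_x\big]\le e^{nh^2-c_0n}\le1 .
\]

\paragraph{Case 2: $u_1\le\xi(R_{xy})<u_0$.}
Take absolute values and drop both indicators. Each pair then contributes at most $e^{nh^2}e^{n\sigma^2\xi(R_{xy})}$. In this class $R_{xy}^2\ge\xi(R_{xy})\ge u_1$. By Lemma~\ref{lem:small}, the total is at most $C_0e^{nh^2-\theta u_1n}\le C_0$.

\paragraph{Case 3: $\xi(R_{xy})<u_1$.}
Without the indicators, each expectation would equal $e^{n|z|^2\xi(R_{xy})}$. By Lemma~\ref{lem:small}, the contribution would then be at most $C_0$ in modulus.

Since $1-\one_{G_x}\one_{G_y}\le\one_{G_x^c}+\one_{G_y^c}$, inserting the indicators changes the contribution by at most
\begin{equation}\label{eq:disturb}
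2e^{nh^2}\Avg_x\E_{\sigma,x}\big[\one_{G_x^c}N_x\big],\qquad\text{where}\quad N_x=\Avg_y\one\big[\xi(R_{xy})<u_1\big]\,w_y(\sigma).
\end{equation}
Under $Q_{\sigma,x}$, write $g=\hat g+\sigma v_x$ with $\hat g$ standard. The shift multiplies $w_y(\sigma)$ by $e^{n\sigma^2\xi(R_{xy})}$. Hence
\[
N_x\le e^{n\beta_1^2u_1}X(\sigma;\hat g)\le e^{c_0\eta n/4}X(\sigma;\hat g).
\]
Now apply H\"older's inequality with both parts of Lemma~\ref{lem:aligned}. Using $\eta/(1+\eta)\ge\eta/2$, we obtain
\[
\E_{\sigma,x}\big[\one_{G_x^c}N_x\big]\le e^{c_0\eta n/4}\cdot C_1\cdot e^{-c_0\eta n/2}=C_1e^{-c_0\eta n/4}.
\]
So \eqref{eq:disturb} is at most $2C_1$.

\medskip
Adding the three cases gives $\E|Y|^2\le1+2C_0+2C_1$, and the theorem follows.
\end{proof}

The same lemmas show that, with constant probability, $X(\beta)\ge1/2$ and $\log X(\beta)$ has a bounded gradient in $g$. Lemma~\ref{lem:lower} then follows by convexity, as we show in Appendix~\ref{app:complex}.

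\section{Modifications for Worst-Case Instances}\label{sec:worst}

In the worst case there is no natural normalization like $X$, but one can extrapolate $\log Z$ wherever $Z$ has no zeros. We give one example. For an $n$-vertex graph $G$ with edge weights $b_e\in(0,1]$, the ferromagnetic Ising partition function is
\[
Z_G(\lambda)=\sum_{S\subseteq V(G)}\lambda^{|S|}\prod_{e\in\partial S}b_e ,
\]
where $\partial S$ is the set of edges with exactly one endpoint in $S$. All roots of $Z_G$ lie on the unit circle \cite{LY}, and $Z_G(\lambda)$ has an FPRAS for real $\lambda>0$ \cite{JS}. For complex $\lambda$ off the circle, Liu, Sinclair and Srivastava \cite{LSS} gave a deterministic algorithm that runs in polynomial time on bounded-degree graphs. Randomization removes the degree restriction.

\begin{theorem}
Fix $\lambda\in\mathbb C$ with $|\lambda|\ne1$. There is a randomized algorithm that, given any weighted graph $G$ and $\eps\in(0,1)$, runs in time polynomial in the input size and $1/\eps$. With probability at least $3/4$ it returns $e^uZ_G(\lambda)$ for some complex $u$ with $|u|\le\eps$.
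\end{theorem}

\begin{proof}
Since $Z_G(\lambda)=\lambda^nZ_G(1/\lambda)$, assume $|\lambda|<1$. Let $\zeta_1,\dots,\zeta_n$ be the roots of $Z_G$. The map $m(y)=(2y+1)/(y+2)$ is an automorphism of the unit disc. Put
\[
f(y)=\sum_j\log\big(1-m(y)/\zeta_j\big),\qquad y^*=m^{-1}(\lambda),\qquad r=\frac{1+|y^*|}{2},\qquad a=\frac{r-|y^*|}{3}.
\]
As $Z_G(0)=1$, we have $e^{f}=Z_G\circ m$. On $|y|\le r$ we have $|m(y)|\le m(r)<1$, so $|f|=O(n)$ there.

Since $a\le1/6$, the nodes are mapped into $(0,1)$. There $f$ is the real logarithm of $Z_G\circ m$, and \cite{JS} estimates it to any inverse-polynomial additive error. Lemma~\ref{lem:extrap} with $K=O(\log(n/\eps))$ then gives $f(y^*)$ to within $\eps$.
\end{proof}

\section{Future Research}

Our argument says nothing about $\beta\ge\beta_c$, and we do not know whether the problem becomes hard there. Below $\beta_c$, it would be interesting to have a deterministic polynomial-time algorithm, or a running time whose exponent stays bounded near the transition. An external field appears to need a new normalization, because the partition function is then no longer comparable to its mean. Finally, does an analogue of Theorem~\ref{thm:complex} hold for sparse random constraint satisfaction problems up to the condensation threshold?

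\appendix
\section{Proofs}

\subsection{Proofs from Section~\ref{sec:alg}}\label{app:alg}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Identify $H$ with its multilinear extension. A tuple $(i_1,\dots,i_p)$ contributes to the monomial indexed by the set $S$ of indices that occur in it an odd number of times.

Fix $x\in\cube$ and unit vectors $u,u'$. The variable $u^\top\nabla^2H(x)u'$ is a centered Gaussian. By Cauchy--Schwarz, a tuple with set $S$ contributes at most
\[
\gamma_p^2\,n^{1-p}D^2\sum_{i\ne j\in S}u_i^2u_j'^2
\]
to its variance. At most $D^2n^{p-2}$ tuples of length $p$ contain two given distinct indices. So the variance is at most $D^4/n$.

Take a $1/4$-net of the unit sphere with at most $9^n$ points. The operator norm of a matrix is at most twice the maximum modulus of its bilinear form over pairs of net points. A union bound over $x$, $u$ and $u'$ shows that
\[
\max_{x\in\cube}\|\nabla^2H(x)\|_{\rm op}\le8D^2,
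\]
except with probability $2\cdot162^ne^{-8n}\le2e^{-n}$. The bound extends to $[-1,1]^n$ by multilinearity. Also $\max_x|H(x)|\le2n$, except with probability $2\cdot2^ne^{-2n}\le2e^{-n}$. Assume both bounds, and let $b=a_0/(8D^2)$.

For $|t|\le b$, Fact~\ref{fact:glauber} gives spectral gap $\Omega(1/n)$. Every configuration has Gibbs probability at least $2^{-n}e^{-4bn}$, and Glauber dynamics has nonnegative eigenvalues. So $O(n(n+\log(1/\delta')))$ steps give a sample within total variation distance $\delta'$ of the Gibbs measure.

Let $k=\lceil2bn\rceil$ and $t_j=jt/k$. Since $Z(0)=1$,
\[
Z(t)=\prod_{j=0}^{k-1}\big\langle e^{tH/k}\big\rangle_{t_j},
\]
and $e^{tH/k}$ takes values in $[1/e,e]$. By Hoeffding's inequality, $(n/\delta)^{O(1)}$ samples estimate every factor to relative error $\delta/(8k)$ and estimate $\langle\varphi\rangle_t$ to additive error $\delta/4$. The total failure probability, including the sampling error, can be made at most $\delta$. This gives $X(t)$ to relative error $\delta/4$, and $X_\varphi(t)=X(t)\langle\varphi\rangle_t$ to additive error $\delta X(t)$.
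\end{proof}

\subsection{Proofs from Section~\ref{sec:complex}}\label{app:complex}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Write $Q=Q_{\beta_2}$ and $L=\log X(\beta_2)$, so that $dQ=e^L\,d\!\Pr$. Suppose that for arbitrarily large $n$ there is an event $E$ with $\Pr[E]\le e^{-cn}$ and $Q(E)\ge1/2$. Then
\[
Q\big(E\cap\{L\le cn/2\}\big)\le e^{cn/2}\Pr[E]\le e^{-cn/2},
\]
and so $Q(L>cn/2)\ge1/3$.

The law of $L$ under $Q$ is its law under any single $Q_{\beta_2,x}$, which is a shifted standard Gaussian measure. As $L$ is $\beta_2\sqrt n$-Lipschitz, Fact~\ref{fact:conc} shows that its mean under $Q$ is at least $cn/2-O(\sqrt n)$. Using the fact again, $Q(L\le cn/4)\le e^{-c'n}$ for a constant $c'>0$. Therefore
\[
\Pr\big[-c'n/2\le L\le cn/4\big]\le e^{c'n/2}\,Q(L\le cn/4)\le e^{-c'n/2}.
\]
Markov's inequality gives $\Pr[L>cn/4]\le e^{-cn/4}$. So $\Pr[L<-c'n/2]\to1$ along these $n$. But $\E L=o(n)$ because $\beta_2$ is annealed, and $L$ lies within $O(\sqrt n)$ of $\E L$ with probability at least $1/2$. This is a contradiction.
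\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We first show that $2\gamma_2^2\beta_2^2\le1$. Let $W_{ij}=(g_{ij}+g_{ji})/\sqrt{2n}$. Under $\Pr$ this is a GOE matrix. Under $Q_{\beta_2,x}$ it is a GOE matrix plus $\lambda xx^\top/n$, where $\lambda=\sqrt2\,\gamma_2\beta_2$.

Suppose that $\lambda>1$, and fix $s_0$ with $2<s_0<\lambda+1/\lambda$. The function $\lambda_{\max}(W)$ is $\sqrt{2/n}$-Lipschitz in $g$. By Facts~\ref{fact:conc} and~\ref{fact:bbp}, the event $\lambda_{\max}(W)\ge s_0$ has probability $e^{-\Omega(n)}$ under $\Pr$ and $1-o(1)$ under $Q_{\beta_2}$. This contradicts Lemma~\ref{lem:test}.

Since $\bar\beta<\beta_2$, we can now choose $\rho_0\in(0,1/2]$ with
\[
\alpha:=2\bar\beta^2(\gamma_2^2+\rho_0)<1 .
\]
Set $u_0=(\gamma_2^2+\rho_0)\rho_0^2<1$ and $\theta=(1-\alpha)/4$.

Let $t\in[-1,1]$ satisfy $\xi(t)<u_0$. We claim that $\xi(t)\le(\gamma_2^2+\rho_0)t^2$. For $|t|\le\rho_0$ this holds because $\xi(t)\le\gamma_2^2t^2+|t|^3$. For $|t|>\rho_0$ it holds by the choice of $u_0$. Hence $s^2\xi(t)\le\alpha t^2/2$ for all $s\in[0,\bar\beta]$. The average in the lemma is therefore at most $\Avg_y\exp(\alpha'nR_{xy}^2/2)$, where $\alpha'=\alpha+2\theta<1$.

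With $N$ a standard Gaussian variable,
\[
\Avg_ye^{\alpha'nR_{xy}^2/2}=\E\Avg_ye^{\sqrt{\alpha'n}\,NR_{xy}}=\E\cosh^n\!\big(N\sqrt{\alpha'/n}\big)\le\E e^{\alpha'N^2/2}=(1-\alpha')^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
We follow Talagrand's convexity argument \cite{Tal03}. All weights in this proof, including those in $F_x$ and $G_x$, are taken at $\sigma=\beta$.

Since $\E X=1$, H\"older's inequality and Lemma~\ref{lem:aligned} give
\[
\tfrac12\le\E\big[X\,\one_{X\ge1/2}\big]\le C_1\Pr[X\ge1/2]^{\eta/(1+\eta)} .
\]
So $\Pr[X\ge1/2]\ge3p_0$ for a constant $p_0>0$. Define
\[
U=\Avg_{x,y}\one\big[\xi(R_{xy})<u_0\big]\,nR_{xy}^2\,w_xw_y,\qquad B=\Avg_xw_x\one_{G_x^c}.
\]
Lemma~\ref{lem:small} gives $\E U\le C_0/\theta$, and Lemma~\ref{lem:aligned} gives $\E B\le e^{-c_0n}$. We have $F_x\le e^{-c_0n}$ on $G_x$, and $F_x\le X$ always. It follows that
\[
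\|\nabla_g\log X\|^2=\frac{\beta^2}{X^2}\Avg_{x,y}n\xi(R_{xy})\,w_xw_y\le\frac{\beta^2}{X^2}\Big(U+n\Avg_xw_xF_x\Big)\le\frac{\beta^2U}{X^2}+\frac{\beta^2n(e^{-c_0n}+B)}{X}.
\]
By Markov's inequality, each of the bounds $U\le C_0/(\theta p_0)$ and $B\le e^{-c_0n}/p_0$ fails with probability at most $p_0$. So there is a constant $L$ such that the closed set
\[
\mathcal A=\big\{g:\ X\ge1/2\ \text{ and }\ \|\nabla_g\log X\|\le L\big\}
\]
has probability at least $p_0$.

Since $\log X$ is convex in $g$, it lies above its tangent plane at a nearest point of $\mathcal A$. Thus, for every $g$,
\[
\log X\ge-\log2-L\operatorname{dist}(g,\mathcal A).
\]
The distance is $1$-Lipschitz and vanishes with probability at least $p_0$. By Fact~\ref{fact:conc}, its mean is at most $\sqrt{2\log(1/p_0)}$, and it exceeds its mean by $\sqrt{2A\log n}$ with probability at most $n^{-A}$. Outside that event $\log X\ge-O(\sqrt{\log n})$, which is at least $-A\log n$ for large $n$.
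\end{proof}

\end{document}
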